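\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Fbar{\overline{\mathbb F}_p}
\def\Qbar{\overline{\mathbb Q}_\ell}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\e{\varepsilon}
\def\Xh{\widehat X}
\def\Pic{{\rm Pic}}
\def\Ad{{\rm Ad}}

\title[Polarized endomorphisms]{Polarized endomorphisms,
\'etale fundamental groups and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An endomorphism of a projective variety is called {\em polarized} if it
multiplies some ample class by an integer greater than $1$.
In every characteristic, a projective variety has an \'etale polarized
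endomorphism if and only if it is a finite \'etale quotient of an abelian
variety. In particular, a smooth projective variety of non-negative Kodaira
dimension with a separable polarized endomorphism is such a quotient.
In positive characteristic this was known only under additional hypotheses.
The proof is a study of the induced endomorphism of the \'etale fundamental
group.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $d\ge1$ over an algebraically
closed field $k$. A morphism $f:X\to X$ is said to be {\em polarized} if there
are an ample line bundle $L$ and an integer $q\ge2$ such that $f^*L$ is
numerically equivalent to $L^q$. Such a map is finite, of degree $q^d$.
The \'etale ones are the algebraic counterparts of expanding maps of closed
manifolds, which exist only on infranilmanifolds \cite{Gr}.
In characteristic zero, Fakhruddin \cite[Theorem 4.2]{Fa} showed that a smooth
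projective variety of non-negative Kodaira dimension with a polarized
endomorphism has a finite \'etale cover that is an abelian variety.
A version for singular varieties was conjectured by Nakayama and Zhang
\cite{NZ} and proved by Greb, Kebekus and Peternell \cite{GKP}.
These results depend on complex differential geometry.

Over a finite field every projective variety has a polarized endomorphism,
namely the Frobenius map, so in characteristic $p$ one has to assume that $f$
is separable. Whether Fakhruddin's theorem holds under that assumption has
remained open. Cascini, Meng and Zhang \cite{CMZ} developed the theory of such
maps, with emphasis on dimension at most three. When $X$ is Frobenius split
one can appeal to the work of Mehta and Srinivas \cite{MS} and of Ejiri and
Yoshikawa \cite{EY} on flat tangent bundles. The most recent advance known to
us is due to Rai \cite{Rai}, who proves the theorem assuming that the
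\'etale fundamental group of $X$ has an abelian subgroup of finite index.
We shall show that no extra hypothesis is needed.

\begin{letterthm}\label{t:A}
Let $X$ be a projective variety of positive dimension over an algebraically
closed field. The following are equivalent:
\begin{enumerate}
\item $X$ has an \'etale polarized endomorphism;
\item $X$ is smooth, has a separable polarized endomorphism, and either has
non-negative Kodaira dimension or is not uniruled;
\item some finite \'etale cover of $X$ is an abelian variety.
\end{enumerate}
\end{letterthm}

The endomorphisms themselves can also be described.

\begin{letterthm}\label{t:B}
Let $f$ be an endomorphism as in {\rm(1)} or {\rm(2)}. There is a finite
\'etale Galois cover $A\to X$ such that $A$ is an abelian variety and $f$ lifts
to an isogeny of $A$ followed by a translation. If the characteristic divides
$q$, then $A$ is ordinary.
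\end{letterthm}

Our starting point is the method by which Bridson, Groves, Hillman and Martin
\cite{BGHM}, following Hirshon \cite{Hi}, study open self-maps of manifolds.
They pass to the induced endomorphism $\varphi$ of the fundamental group, whose
image has finite index. As there are only finitely many subgroups of each
index, the iterates of $\varphi$ eventually stabilise modulo suitable
subgroups of finite index, and one may move to a $\varphi$-invariant subgroup
from which torsion has been removed. A multiplicative invariant then
constrains $\varphi$. These steps make sense for the \'etale fundamental group
$G$, with the degree of $L$ as the multiplicative invariant.

In Section \ref{s:N} the stabilisation splits $G$ as $N\rtimes Q$, where
$\varphi$ contracts $N$ and is an automorphism of $Q$, and we show that $N$ is a
product of nilpotent $\ell$-adic Lie groups. The difficulty is to control the
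action of $Q$ on $N$, since there is no metric for $f$ to expand. The main new
argument is in Section \ref{s:loc}. The hard Lefschetz theorem forces all but
finitely many irreducible arithmetic representations of $Q$ to have no
cohomology on $X$, and by the trace formula this rules out semisimple
monodromy. In Section \ref{s:prime} we deduce the theorems when $p\nmid q$.
The case $p\mid q$ is treated in Section \ref{s:p}, by counting roots of $L$.

\section{Geometric preliminaries}\label{s:prelim}

Varieties are reduced and irreducible, and a {\em cover} is a connected finite
\'etale cover. Throughout, $f$, $L$, $q$ and $d$ are as in the introduction.

\begin{lemma}\label{l:etale}
An endomorphism as in Theorem {\rm\ref{t:A}(2)} is \'etale.
\end{lemma}

\begin{proof}
We have $K_X\cdot L^{d-1}\ge0$. This is clear if the Kodaira dimension is
non-negative, and is the theorem of Miyaoka and Mori \cite{MM} if $X$ is not
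uniruled. As $f$ is separable, $K_X=f^*K_X+R$, where $R$ is an effective divisor
supported on the locus where $f$ is not \'etale. The projection formula gives
$R\cdot L^{d-1}=(1-q)K_X\cdot L^{d-1}\le0$, so $R=0$.
\end{proof}

From now on $f$ is \'etale and polarized.

\begin{lemma}\label{l:inv}
If $Z\subseteq X$ is closed and non-empty and $f^{-1}(Z)=Z$, then $Z=X$.
In particular, $X$ is smooth.
\end{lemma}

\begin{proof}
The components of $Z$ are permuted by $f$, so after passing to an iterate we
may assume that $Z$ is irreducible. Then $f:Z\to Z$ is \'etale of degree $q^d$.
By the projection formula its degree is $q^{\dim Z}$, so $Z=X$. For the last
assertion, take $Z$ to be the singular locus.
\end{proof}

The \'etale fundamental group $G$ of $X$ is topologically finitely generated
\cite[X.2.9]{SGA}. Hence the intersection $G(m)$ of its open subgroups of index
at most $m$ is open. Taking preimages does not increase the index, so every
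continuous endomorphism of $G$ maps $G(m)$ into itself
(cf.~\cite[Section 4]{BGHM}). Writing $X_m\to X$ for the Galois cover
corresponding to $G(m)$, we obtain:

\begin{lemma}\label{l:lift}
The map $f$ lifts to an \'etale polarized endomorphism of $X_m$, with the same
$q$. Every cover of $X$ is dominated by some $X_m$.
\end{lemma}

Sections \ref{s:N} to \ref{s:p} are devoted to the following statement.

\begin{theorem}\label{t:main}
Some cover of $X$ is an abelian variety, which may be taken to be ordinary if
the characteristic divides $q$.
\end{theorem}

\begin{lemma}\label{l:spec}
It suffices to prove Theorem {\rm\ref{t:main}} over the fields $\Fbar$.
\end{lemma}

\begin{proof}
Spread out $(X,f,L)$ over a regular finitely generated subring of $k$, so that
the family is smooth and projective with connected geometric fibres, and $f$
is \'etale and polarized on each of them. Let $\mathcal O$ be the strict
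henselisation at a closed point. By assumption the special fibre has a cover
that is an abelian variety. This extends to a cover of the family over
$\mathcal O$, which has a section. A smooth projective family with a section
over a connected noetherian base is an abelian scheme as soon as one geometric
fibre is an abelian variety \cite[Theorem 6.14]{GIT}. Its generic fibre gives
the required cover of $X$, and is ordinary if the special fibre is.
\end{proof}

So we assume that $k=\Fbar$. Every point of $X$ then has finite forward orbit.
Replacing $f$ by an iterate, we may suppose that it fixes a point $x$, which we
use as base point.

\section{The contracting subgroup}\label{s:N}

The induced map $\varphi:G\to G$ is injective, and its image has index $q^d$.
The $G$-set $G/\varphi^n(G)$ is the fibre $f^{-n}(x)$. The following
decomposition is due to Reid \cite{Re}. It was applied to self-embeddings of
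discrete groups in \cite{HLL}.

\begin{lemma}\label{l:reid}
Let $N=\{g\in G\mid\varphi^n(g)\to1\}$ and $Q=\bigcap_n\varphi^n(G)$. These
subgroups are closed, and $G=N\rtimes Q$. Moreover $\varphi(Q)=Q$ and
$[N:\varphi(N)]=q^d$.
\end{lemma}

\begin{proof}
On the finite group $G/G(m)$ the maps induced by $\varphi^{n!}$ agree for large
$n$, and their common value is idempotent. In the limit we obtain a continuous
idempotent endomorphism of $G$ that commutes with $\varphi$. The powers of
$\varphi$ tend uniformly to $1$ on its kernel, and $\varphi$ maps its image onto
itself. So the kernel is $N$, the image is $Q$, and
$\varphi^n(G)=\varphi^n(N)\rtimes Q$.
\end{proof}

Thus $\varprojlim f^{-n}(x)=G/Q$ can be identified with $N$, on which $N$ acts by
translation and $Q$ by conjugation.

We need a similar idempotent on cohomology. Let $\Xh=\varprojlim X_m$. For a
closed subgroup $H\le G$, let $\Xh/H$ be the limit of the covers corresponding to
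the open subgroups that contain $H$. A discrete torsion $G$-module $M$ defines
an \'etale sheaf on $X$. We regard $Q$-modules as $G$-modules on which $N$ acts
trivially, and write $C(Y,\Lambda)$ for the locally constant functions
$Y\to\Lambda$.

Let $M$ be a finite $Q$-module. Then $G$ acts on it through some quotient
$G/NG(m)$, on which $\varphi^{n!}$ induces the identity for large $n$. So
$(f^{n!})^*$ is an endomorphism of the finite group $H^i(X;M)$. For large $n$ it
is an idempotent that does not depend on $n$; call it $\e$. The same definition
applies to the hypercohomology of a finite complex of $Q$-modules, and to the
associated spectral sequences. It is natural in $M$, so it extends by direct
limits to discrete torsion $Q$-modules and to complexes of them that are
bounded below.

\begin{lemma}\label{l:fit}
For every torsion abelian group $\Lambda$, the map
\[
\e H^i(X;C(G/N,\Lambda))\longrightarrow H^i(X;C(G,\Lambda))
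\]
is an isomorphism. In particular, the restriction map
$H^i(\Xh/N;\Lambda)\to H^i(\Xh;\Lambda)$ is onto.
\end{lemma}

\begin{proof}
The scheme $\Xh/Q$ is the limit of the covers $f^n:X\to X$. So if $M$ is a
finite $Q$-module, $H^i(\Xh/Q;M)$ is the direct limit of the finite group
$H^i(X;M)$ under repeated application of $(f^{n!})^*$, for one large $n$. Hence
restriction gives an isomorphism $\e H^i(X;M)\to H^i(\Xh/Q;M)$. This persists
for all discrete torsion $Q$-modules. Take $M=C(G/N,\Lambda)=C(Q,\Lambda)$.
By Shapiro's lemma,
\[
H^i(X;M)=H^i(\Xh/N;\Lambda),\qquad
H^i(\Xh/Q;M)=H^i(\Xh;\Lambda)=H^i(X;C(G,\Lambda)),
\]
and both maps in question become restriction from $\Xh/N$ to $\Xh$.
\end{proof}

The next proof is Borel's argument for actions whose fibre is totally
non-homologous to zero \cite{Bo}. Transformation groups were used for a
related purpose by van Limbeek \cite{vL}, for self-covers all of whose
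iterates are regular.

\begin{lemma}\label{l:tf}
The group $N$ is torsion-free.
\end{lemma}

\begin{proof}
Suppose that $C\le N$ has prime order $\ell$, and consider the multiplicative
spectral sequence
\[
E_2^{ab}=H^a(C;H^b(\Xh;\F_\ell))\Longrightarrow H^{a+b}(\Xh/C;\F_\ell).
\]
By Lemma \ref{l:fit}, every class on $\Xh$ comes from $\Xh/C$. So $C$ acts
trivially on $H^*(\Xh;\F_\ell)$, and the column $a=0$ consists of permanent
cycles. This column and the row $b=0$ generate $E_2$, so all differentials
vanish. Therefore $H^a(\Xh/C;\F_\ell)\ne0$ for all $a$. This is impossible for
$a>2d$, because $\Xh/C$ is a limit of projective varieties of dimension $d$.
\end{proof}

\begin{proposition}\label{p:N}
We have $N=\prod_{\ell\mid q}N_\ell$, where $N_\ell$ is a compact open subgroup
of the group of $\Q_\ell$-points of a unipotent algebraic group.
\end{proposition}

\begin{proof}
The direct limit of $N\xrightarrow{\varphi}N\xrightarrow{\varphi}\cdots$ is a
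totally disconnected locally compact group that contains $N$ as an open
subgroup, and $\varphi$ extends to a contractive automorphism of it. By
Gl\"ockner and Willis \cite[Theorem B]{GW}, such a group is the direct product
of a torsion group and finitely many $\ell$-adic Lie groups, for distinct
primes $\ell$, each invariant under the automorphism. The torsion factor is
trivial by Lemma \ref{l:tf}. An $\ell$-adic Lie group with a contractive
automorphism is a unipotent algebraic group \cite[Theorem 3.5]{Wa}. Its compact
subgroups are pro-$\ell$, so $N$ is the product of its projections $N_\ell$.
If $N_\ell\neq1$, then $[N_\ell:\varphi(N_\ell)]$ is a non-trivial power of
$\ell$. The product of these indices is $q^d$, so the primes that occur are the
divisors of $q$.
\end{proof}

In particular $N_\ell$ is an iterated extension of copies of $\Z_\ell$, and
$H^b(N;\Z_\ell)$ is a finitely generated $\Z_\ell$-module for each $b$. We write
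$\n_\ell$ for the Lie algebra of $N_\ell$, and $\Ad_\ell$ for the action on it by
conjugation. Replacing $X$ by $X_m$ replaces $N$ by its open subgroup
$N\cap G(m)$, so it does not change $\n_\ell$.

\section{Local systems}\label{s:loc}

In this section $\ell$ is a prime that divides $q$ and is different from $p$.
Representations are continuous, finite dimensional and over $\Qbar$, and we
ignore Tate twists. A representation $W$ of $Q$ is defined by a lattice $W_0$
over the integers of a finite extension of $\Q_\ell$. The idempotents $\e$ for
the modules $W_0/\ell^jW_0$ give an idempotent $\e$ on $H^i(X;W)$.

\begin{proposition}\label{p:ss}
For every representation $W$ of $Q$ there is a spectral sequence
\[
E_2^{ab}=\e H^a(X;H^b(N;\Q_\ell)\otimes W)\Longrightarrow H^{a+b}(X;W),
\]
whose edge map $E_2^{i,0}\to H^i(X;W)$ is the inclusion of $\e H^i(X;W)$.
\end{proposition}

\begin{proof}
Let $M=W_0/\ell^jW_0$. Choose an injective resolution $I^\bullet$ of $M$, in the
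category of discrete $\ell$-primary $G$-modules, by direct sums of copies of
$C(G,\Q_\ell/\Z_\ell)$. Then $J^\bullet=(I^\bullet)^N$ is a complex of
$Q$-modules with cohomology $H^*(N;M)$. By Lemma \ref{l:fit}, the inclusion
$J^\bullet\to I^\bullet$ induces isomorphisms $\e H^a(X;J^b)\to H^a(X;I^b)$.
Comparing the first spectral sequences of hypercohomology, we see that
\[
\e\mathbb H^*(X;J^\bullet)\cong\mathbb H^*(X;I^\bullet)=H^*(X;M).
\]
Applying $\e$ to the second spectral sequence of $J^\bullet$ now gives
\[
\e H^a(X;H^b(N;M))\Longrightarrow H^{a+b}(X;M),
\]
naturally in $M$. The edge map is induced by $M=H^0(J^\bullet)\subseteq J^0$, so
it is the inclusion.

All the terms are finite, so we may pass to the inverse limit over $j$. As
$H^*(N;\Z_\ell)$ is finitely generated in each degree, the inverse systems
$H^b(N;W_0/\ell^jW_0)$ and $(H^b(N;\Z_\ell)\otimes W_0)/\ell^j$ are
pro-isomorphic. It remains to extend scalars to $\Qbar$.
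\end{proof}

For $0\le i\le d$, define a pairing between $H^i(X;W)$ and $H^i(X;W^*)$ by
\[
\langle\xi,\zeta\rangle=\int_X\xi\cup\zeta\cup c_1(L)^{d-i}.
\]

\begin{lemma}\label{l:orth}
If $W$ is a representation of $Q$ and $1\le i\le d$, then
$\langle\e\xi,\e\zeta\rangle=0$ for all $\xi$ and $\zeta$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ and $\zeta$ come from $W_0$ and its dual lattice. Let
$g=f^{n!}$. This map has degree $q^{n!d}$ and multiplies $c_1(L)$ by $q^{n!}$.
So the pairing for the local system $g^*W$ satisfies
\[
\langle g^*\xi,g^*\zeta\rangle=q^{n!i}\langle\xi,\zeta\rangle.
\]
Fix $j$ and let $n$ be large. Modulo $\ell^j$ the left side equals
$\langle\e\xi,\e\zeta\rangle$, while the right side vanishes because
$\ell\mid q$.
\end{proof}

Choose a finite field $\F_r$ over which $X$, $f$, $L$ and $x$ are defined, and
let $\Pi=G\rtimes\widehat\Z$ be the fundamental group of the model of $X$ over
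$\F_r$. The Frobenius automorphism of $G$ commutes with $\varphi$, so $N$ is
normal in $\Pi$. Hence $\n_\ell$ and $H^b(N;\Q_\ell)$ are representations of
$\Pi$. We call an irreducible representation of $G$ {\em arithmetic} if it is a
composition factor of the restriction of a representation of $\Pi$. This class
is closed under duals, and under passage to composition factors of tensor
products.

For arithmetic $W$ the pairing $\langle\ ,\ \rangle$ is perfect. Indeed, $W$ is a
direct summand of the restriction of an irreducible representation of $\Pi$.
After a twist by a constant character, the latter has determinant of finite
order \cite[1.3.4]{De}, and so is pure, by Lafforgue's theorem
(\cite[VII.7]{La}; see also \cite{De2}). The hard Lefschetz theorem holds for
pure lisse sheaves on smooth projective varieties \cite[5.4.10]{BBD}, and
together with Poincar\'e duality it gives the assertion.

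\begin{theorem}\label{t:finite}
Up to isomorphism, only finitely many irreducible arithmetic representations
$W$ of $G$ are trivial on $N$ and have $H^*(X;W)\ne0$.
\end{theorem}

\begin{proof}
Let $\mathcal S_i$ be the set of such $W$ with $H^i(X;W)\ne0$. By Poincar\'e
duality it suffices to show that $\mathcal S_i$ is finite for $i\le d$. We use
induction on $i$. The set $\mathcal S_0$ contains only the trivial
representation.

Let $1\le i\le d$ and $W\in\mathcal S_i$. As the pairing is perfect, Lemma
\ref{l:orth} shows that $\e$ cannot be the identity on both $H^i(X;W)$ and
$H^i(X;W^*)$. Replacing $W$ by $W^*$ if necessary, we assume that
$\e H^i(X;W)\ne H^i(X;W)$. By Proposition \ref{p:ss}, there is $b$ with
$1\le b\le i$ and
\[
H^{i-b}(X;H^b(N;\Q_\ell)\otimes W)\neq0.
\]
So there is a composition factor $U$ of $H^b(N;\Qbar)$ such that some
composition factor $V$ of $U\otimes W$ lies in $\mathcal S_{i-b}$. There are
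finitely many possibilities for $U$ and, by induction, for $V$. In
characteristic zero a tensor product of irreducible representations is
semisimple, so $W$ is a direct summand of $U^*\otimes V$. This leaves finitely
many possibilities for $W$.
\end{proof}

\begin{theorem}\label{t:unip}
For large $m$, the group $\Ad_\ell(G(m))$ is unipotent.
\end{theorem}

\begin{proof}
After replacing $X$ by some $X_m$, we may assume that the Zariski closure
$\mathbf H$ of $\Ad_\ell(G)$ is connected. Since $\Ad_\ell$ extends to $\Pi$, the
radical of $\mathbf H$ is unipotent, by Grothendieck's global monodromy theorem
\cite[1.3.8]{De}. Let $\mathbf S$ be the adjoint group of the quotient of
$\mathbf H$ by its radical. We must show that $\mathbf S$ is trivial. Suppose
that it is not.

The group $\Pi$ acts on $\mathbf S$ by conjugation, and $\mathbf S$ has finite
outer automorphism group. So after enlarging $\F_r$ we obtain a continuous
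homomorphism $\rho:\Pi\to\mathbf S(\Qbar)$ with $\rho(G)$ Zariski dense. It is
trivial on $N$, because $\Ad_\ell(N)$ is unipotent and normal. Theorem
\ref{t:finite} implies that $H^*(X;W)=0$ for all but finitely many irreducible
algebraic representations $W$ of $\mathbf S$.

Let $R$ be the ring of regular class functions on $\mathbf S$. It is an
integral domain, with the irreducible characters $\chi_W$ as a basis. For
$y\in X(\F_r)$ let $s_y$ be the image under $\rho$ of a Frobenius element at
$y$, and put
\[
\mu(u)=\sum_{y\in X(\F_r)}u(s_y)\qquad(u\in R).
\]
By the Grothendieck--Lefschetz trace formula, $\mu(\chi_W)=0$ for all but
finitely many $W$. So $h=\sum_W\mu(\chi_W)\chi_{W^*}$ is an element of $R$. If
$I(u)$ denotes the coefficient of the trivial character in $u$, then
$\mu(u)=I(uh)$ for all $u\in R$. Also $h\neq0$, because
$\mu(1)=|X(\F_r)|>0$.

Choose a non-constant $\chi\in R$ and let $u=\prod_y(\chi-\chi(s_y))$. Then
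$u\ne0$, but $I(uhw)=\mu(uw)=0$ for every $w\in R$. Letting $w$ run over the
irreducible characters, we find that $uh=0$. This is a contradiction.
\end{proof}

\section{Degrees prime to the characteristic}\label{s:prime}

Here we prove Theorem \ref{t:main} when $p\nmid q$. By Theorem \ref{t:unip}, we
may replace $X$ by a cover and assume that $\Ad_\ell(G)$ is unipotent for every
$\ell\mid q$. We shall show that $X$ is then an abelian variety.

Let $P$ be the permutation group that $G$ induces on
$G/Q=\varprojlim f^{-n}(x)$. It is the semidirect product of $N$ with the image
of $Q$ in ${\rm Aut}(N)$. So $P=\prod_{\ell\mid q}P_\ell$, where $P_\ell$ is a
compact subgroup of a unipotent group over $\Q_\ell$. In particular $P$ is
torsion-free. Since $\Pi$ also acts on the fibres $f^{-n}(x)$, it acts on each
$P_\ell$ by conjugation. Let $\alpha:X\to A$ be the Albanese map, with
$\alpha(x)=0$.

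\begin{lemma}\label{l:alb}
The map $\alpha$ is finite.
\end{lemma}

\begin{proof}
If not, there is a non-constant map $u:C\to X$ from a smooth projective curve
such that $\alpha u$ is constant. Enlarge $\F_r$ so that $C$, $u$ and a base
point of $C$ are defined over it. We claim that $\pi_1(C)$ has trivial image in
each $P_\ell$.

Let $\p=\p^1\supseteq\p^2\supseteq\cdots$ be the lower central series of the
Lie algebra of $P_\ell$, and let $P^j$ be the subgroup of elements whose
logarithm lies in $\p^j$. Then $P^j/P^{j+1}$ embeds in $\p^j/\p^{j+1}$, on which
$G$ acts trivially. The space $\p/\p^2$ is a quotient of the rational Tate
module $V_\ell A$, so $\p^j/\p^{j+1}$ is a quotient of $(V_\ell A)^{\otimes j}$.
By Weil's theorem, the eigenvalues of Frobenius on it have absolute value
$r^{j/2}$.

The image of $\pi_1(C)$ lies in $P^2$, because $\alpha u$ is constant. If it lies
in $P^j$ with $j\ge2$, we obtain a Frobenius-equivariant map
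$V_\ell({\rm Jac}\,C)\to\p^j/\p^{j+1}$. The eigenvalues on the source have
absolute value $r^{1/2}$, so this map is zero and the image lies in $P^{j+1}$.
This proves the claim.

It follows that for every $n$ there is a map $u_n:C\to X$ with $f^nu_n=u$. Then
$\deg u^*L=q^n\deg u_n^*L\ge q^n$ for all $n$, which is absurd.
\end{proof}

\begin{lemma}\label{l:ab}
The group $P$ is abelian. Hence every cover $f^n:X\to X$ is Galois.
\end{lemma}

\begin{proof}
There is an endomorphism $\psi$ of $A$ with $\alpha f=\psi\alpha$. It is onto,
since $\alpha(X)$ generates $A$, so it is an isogeny. Write $\psi^n=\theta\iota$,
where $\iota$ is a purely inseparable isogeny and $\theta$ is an \'etale one.
Then $\iota\alpha$ gives a map from the cover $f^n$ to the pull-back of $\theta$
along $\alpha$, and hence a $G$-equivariant map $f^{-n}(x)\to\theta^{-1}(0)$.
The action of $G$ on the target factors through an abelian group.

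Let $c$ bound the number of points in a fibre of $\alpha$. We have shown that the
orbits of $[P,P]$ in $f^{-n}(x)$ have at most $c$ points, for every $n$. So
$g^{c!}=1$ for all $g\in[P,P]$. As $P$ is torsion-free, $[P,P]=1$.
\end{proof}

To finish, we use the union $T$ of the deck groups of the maps $f^n$, as van
Limbeek does for K\"ahler manifolds in \cite{vL}; compare also \cite{Rai}.

\begin{proposition}\label{p:ab}
The variety $X$ is an abelian variety.
\end{proposition}

\begin{proof}
By Lemma \ref{l:ab}, the orbit $Tx$ is $\bigcup_nf^{-n}(x)$. This set is its own
preimage under the open map $f$, so the same is true of its closure. By Lemma
\ref{l:inv}, $Tx$ is dense.

Deck transformations of $f^n$ fix $(f^n)^*L$, so $T$ fixes the numerical class of
$L$. The automorphisms of $X$ that fix this class form a group scheme of finite
type, because their graphs all have the same Hilbert polynomial. Let $H$ be its
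reduced identity component. Then $T\cap H$ has finite index in $T$, so $H$ has
a dense orbit in $X$.

Every morphism from a smooth connected affine group to $A$ is constant. So the
orbits of such a subgroup of $H$ lie in fibres of $\alpha$, and the subgroup is
trivial by Lemma \ref{l:alb}. By Chevalley's structure theorem, $H$ is an
abelian variety. Its dense orbit is therefore closed, and $X$ is the quotient
of $H$ by a subgroup scheme.
\end{proof}

\section{Degrees divisible by the characteristic}\label{s:p}

Now suppose that $p\mid q$. Over $\Fbar$ numerically trivial line bundles have
finite order, so after replacing $L$ by a power we have $f^*L\cong L^q$. Let
\[
s=\sup_m\ \dim_{\F_p}\Pic(X_m)[p].
\]
We shall prove that $s=d$. Recall that for a smooth projective variety $Y$, the
map ${\rm dlog}$ identifies $\Pic(Y)[p]$ with the group of global closed
$1$-forms fixed by the Cartier operator \cite[III.4.14]{Mi}. As this operator
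is $p^{-1}$-linear, such forms are independent over $k$ if they are independent
over $\F_p$.

\begin{lemma}\label{l:forms}
A non-zero global $1$-form on $X_m$ has no zeros. Hence $s\le d$.
\end{lemma}

\begin{proof}
The lift of $f$ acts injectively on $H^0(X_m,\Omega^1)$. Invertible matrices over
$\Fbar$ have finite order, so some iterate fixes every form. The zero set of a
form is its own preimage under this iterate, and Lemma \ref{l:inv} applies.
Thus $H^0(X_m,\Omega^1)$ injects into each cotangent space.
\end{proof}

\begin{lemma}\label{l:roots}
We have $s\ge d$.
\end{lemma}

\begin{proof}
Fix $n$. The pull-back of $L$ under $f^n$ is a $p^n$-th power. So for some $m$
there are a line bundle $M$ on $X_m$ and an isomorphism $M^{p^n}\cong L_m$, where
$L_m$ is the pull-back of $L$. The isomorphism classes of $p^n$-th roots of $L_m$
form a coset of $\Pic(X_m)[p^n]$, so there are at most $p^{ns}$ of them. They are
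permuted by $\Gamma=G/G(m)$. Hence the stabiliser $\Gamma'$ of the class of $M$
has index at most $p^{ns}$.

The $p^n$-th power map is a bijection of $k^*$. So for each $\gamma\in\Gamma'$
there is exactly one isomorphism $\gamma^*M\to M$ whose $p^n$-th power is the
canonical isomorphism $\gamma^*L_m\to L_m$. By uniqueness these isomorphisms
satisfy the cocycle condition. Therefore $M$ descends to a $p^n$-th root $M'$ of
the pull-back of $L$ to $X_m/\Gamma'$. The bundle $M'$ is ample, and comparing
top self-intersection numbers gives
\[
p^{nd}\le p^{nd}\,(M')^d=[\Gamma:\Gamma']\,(L)^d\le p^{ns}\,(L)^d.
\]
Now let $n\to\infty$.
\end{proof}

\begin{proposition}\label{p:ord}
If $p\mid q$, then some cover of $X$ is an ordinary abelian variety.
\end{proposition}

\begin{proof}
By the two lemmas, the cotangent bundle of some $X_m$ is trivialised by $d$
logarithmic forms. Their product is a non-zero $d$-form fixed by the Cartier
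operator. By Serre duality, Frobenius acts injectively on
$H^d(X_m,\mathcal O)$. Mehta and Srinivas \cite[Lemma 1.1 and Theorem 1]{MS}
prove that a smooth projective variety with trivial tangent bundle and with
this property has a cover that is an abelian variety. The $d$ forms pull back to
independent logarithmic forms on that cover. So its Picard variety has $p$-rank
$d$, and it is ordinary.
\end{proof}

Propositions \ref{p:ab} and \ref{p:ord}, with Lemma \ref{l:spec}, complete the
proof of Theorem \ref{t:main}.

\section{Quotients of abelian varieties}\label{s:end}

We return to an arbitrary algebraically closed field. By the theorem of Serre
and Lang \cite[\S18]{Mu}, a cover of an abelian variety is again an abelian
variety, isogenous to the first.

\begin{proof}[Proof of Theorems \ref{t:A} and \ref{t:B}]
Lemma \ref{l:etale} shows that $(2)\Rightarrow(1)$, and Theorem \ref{t:main}
shows that $(1)\Rightarrow(3)$. If (3) holds, then $X$ is smooth and $K_X$ is
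torsion, so $(3)\Rightarrow(2)$ follows from Proposition \ref{p:conv} below.

For Theorem \ref{t:B}, choose $X_m$ dominating the cover given by Theorem
\ref{t:main}. It is an abelian variety, and is ordinary if that cover is. By
Lemma \ref{l:lift}, $f$ lifts to it. Finally, a finite self-map of an abelian
variety is an isogeny followed by a translation.
\end{proof}

\begin{remark}
If $k$ has characteristic zero, the closed point in Lemma {\rm\ref{l:spec}} can
be chosen with residue characteristic prime to $q$. Section {\rm\ref{s:p}} is
then not needed, and we obtain a proof of Fakhruddin's theorem that makes no use
of Yau's theorem.
\end{remark}

Our argument does not cover singular varieties whose endomorphism is \'etale
only in codimension one. Nor does it cover the weaker hypothesis that
$f^*L\otimes L^{-1}$ is ample, since Lemma \ref{l:orth} needs a single prime that
divides the expansion in every direction. Does Theorem \ref{t:A} extend to
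these settings in characteristic $p$?

\subsection{Quotients have \'etale polarized endomorphisms}

The following averaging construction is standard. Suppose that some cover of
$X$ is an abelian variety. Passing to the Galois closure, we may write
$X=A/\Gamma$, where the finite group $\Gamma$ acts freely on the abelian variety
$A$ by affine maps. Let $c$ be the characteristic of $k$ if this is positive,
and let $c=1$ otherwise. Define
\[
F(y)=y+c\sum_{\gamma\in\Gamma}\bigl(y-\gamma(0)\bigr).
\]
The linear part of $\delta\in\Gamma$ takes $y-\gamma(0)$ to
$\delta(y)-\delta\gamma(0)$, so $F$ commutes with $\Gamma$. The linear part of $F$
is multiplication by $t=1+c|\Gamma|$, which is non-zero in $k$. So $F$ is \'etale
and multiplies every divisor class by $t^2$, up to numerical equivalence. The
map that it induces on $X$ has the same properties, and we have shown:

\begin{proposition}\label{p:conv}
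Every finite \'etale quotient of a non-zero abelian variety has an \'etale
polarized endomorphism.
\end{proposition}

\end{document}
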